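\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\pP}{\mathbb P}
\newcommand{\I}{\mathbb I}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\bg}{\mathbf g}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\lip}{Lip}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Exponential mixing for the complex Ginzburg--Landau equation on the line driven by one Brownian motion}
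\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the damped complex Ginzburg--Landau equation on the real line with an additive white-in-time force. The known mixing theorem requires the noise to excite a large number of modes, which depends on the parameters. We prove that one real Brownian motion is enough: for any deterministic force in $L^2$, the noise $g(x)\dot\beta(t)$ gives exponential mixing for an open dense set of profiles $g\in L^2$. We also give explicit noises with one or two Brownian motions that work for all values of the parameters. The power $q$ in the nonlinearity $|u|^qu$ need not be an integer. It may reach the $L^2$-critical value $4$ if the nonlinearity is dissipative, and the value $2$ if it is conservative. The weight and regularity assumptions of the known theorem are removed.

\medskip\noindent
{\bf AMS subject classifications:} 35Q56, 35R60, 37A25, 60H15, 93B05

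\medskip\noindent
{\bf Keywords:} complex Ginzburg--Landau equation, unbounded domain, degenerate noise, exponential mixing, controllability
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

On a bounded domain, a white noise acting in a few well-chosen directions can make a dissipative PDE mixing for every value of the viscosity. This was shown by Hairer and Mattingly \cite{HM06,HM11}; the book \cite{KS12} describes the general theory. We prove a result of this kind on the real line, for the damped complex Ginzburg--Landau (CGL) equation
\begin{equation}\label{cgl}
\partial_tu+au-\nu\partial_{xx}u+\alpha|u|^qu=h(x)+\eta(t,x),\qquad x\in\R,\qquad u|_{t=0}=u_0.
\end{equation}
Throughout, $a>0$, $\nu=\nu_1+i\nu_2$, $\alpha=\alpha_1+i\alpha_2$, with $\nu_1>0$, $\alpha_1\ge0$, and
\begin{equation}\label{range}
0<q\le4\quad\text{if }\alpha_1>0,\qquad\qquad 0<q\le2\quad\text{if }\alpha_1=0.
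\end{equation}
The phase space is the real Hilbert space $H=L^2(\R;\C)$ with $\langle u,v\rangle=\re\int u\bar v\,\dd x$. The force $h$ belongs to $H$, and
\[
\eta=\partial_t\sum_{j\ge1}\beta_j(t)g_j(x),\qquad \bg=(g_j)\in\ell^2(H),\qquad \|\bg\|^2:=\sum_{j\ge1}\|g_j\|^2<\infty,
\]
where the $\beta_j$ are independent standard real Brownian motions. The directions excited by the noise form the space
\[
\HH=\Big\{\sum c_jg_j:\ c\in\ell^2\Big\},\qquad \|\zeta\|_\HH=\min\Big\{\|c\|_{\ell^2}:\ \zeta=\sum c_jg_j\Big\}.
\]
We call \eqref{cgl} \emph{exponentially mixing} if it has a unique stationary probability measure $\mu$ on $H$ and there are $C,\kappa>0$ such that
\[
\Big|\E f(u(t))-\int_Hf\,\dd\mu\Big|\le C\|f\|_{\lip}\,e^{-\kappa t}(1+\|u_0\|),\qquad t\ge0,
\]
for all $u_0\in H$ and all bounded Lipschitz functions $f:H\to\R$. A function $g\in H^2$ is called \emph{admissible} if it has the following two properties.
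\begin{itemize}
\item[\bf(G1)] For some $c>0$, the equation $|g(x)|=c$ has exactly two solutions $x_1,x_2$, and the slopes $m_k=|g|'(x_k)$ are non-zero and satisfy $|m_1|\ne|m_2|$.
\item[\bf(G2)] If $q\notin\{2,4\}$, then $\{g\ne0\}$ is a bounded interval $(x_-,x_+)$, and $\omega=g/|g|$ extends continuously to $[x_-,x_+]$.
\end{itemize}

\begin{maintheorem}
Assume \eqref{range} and let $h\in H$.
\begin{enumerate}
\item[\rm(a)] Fix $g_2,g_3,\ldots$, which may all be zero. Then \eqref{cgl} is exponentially mixing for every $g_1$ in an open dense subset of $H$.
\item[\rm(b)] Suppose that $\HH$ contains an admissible function $g$, and a function $g_*\in H^2$ such that $h=0$ almost everywhere on $\{g_*=0\}$. Then \eqref{cgl} is exponentially mixing.
\item[\rm(c)] Let $\{e_j\}$ be an orthonormal basis of $H$ and $\mathcal B$ a compact subset of $\ell^2$. There is an integer $N$ such that \eqref{cgl} with $g_j=b_je_j$ is exponentially mixing whenever $b\in\mathcal B$ and $b_j\neq0$ for $j\le N$.
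\end{enumerate}
\end{maintheorem}

The hypotheses of (b) involve neither $a,\nu,\alpha$ nor the amplitude of the noise. Here are three examples.
\begin{itemize}
\item Let $g\in C^2(\R)$ be supported in $[x_-,x_+]$, with $g'>0$ on $(x_-,x_0)$ and $g'<0$ on $(x_0,x_+)$. Then $g$ is admissible unless it is even about $x_0$. Hence one Brownian motion acting through any asymmetric bump, however narrow, is enough if $h$ is supported in $[x_-,x_+]$, and in particular if $h=0$.
\item Adding a second Brownian motion with the profile $g_*=e^{-x^2}$ gives a fixed two-dimensional noise that works for all $h\in H$ and all $q$ in \eqref{range}.
\item If $q\in\{2,4\}$, the single profile $g=g_*=(1+x)e^{-x^2/2}$ works for all $h\in H$ (take $c=1$). Thus any noise that excites the first two Hermite functions is enough.
\end{itemize}

The closest earlier result is due to Nersesyan and Zhao \cite{NZ24}. They prove exponential mixing for $0<q<2$ and $g_j=b_je_j$ under the assumptions
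\[
\varphi h\in H,\qquad\sum_j b_j^2\big(\|\varphi e_j\|^2+\|e_j\|_{H^1}^2\big)<\infty,\qquad\sum_j|\langle h,e_j\rangle|\,\|e_j\|_{H^1}<\infty,
\]
where $\varphi=\log(x^2+2)$, provided that $b_j\ne0$ for $j\le N$ with $N$ large in terms of the data. Part (c) removes these three assumptions and includes the cubic equation and, for $\alpha_1>0$, the quintic one. Parts (a) and (b) remove the need for many modes. The method of \cite{NZ24} has since given polynomial mixing for the Navier--Stokes and Schr\"odinger equations in the whole space \cite{NZ24b,NP26}, again with sufficiently many forced modes. Bounded noise on an unbounded domain is treated in \cite{N22}.

For degenerate white noise, the results known to us concern bounded domains and tori. Besides \cite{HM06,HM11}, we mention the real Ginzburg--Landau equation with four forced directions \cite{PHZ20}, the cubic wave equation \cite{LL26}, and equations with noise localized in a subdomain \cite{LXZ26a,LXZ26b}. For degenerate bounded noise, including the CGL equation on a torus, see \cite{KNS20,N21}. We know of no earlier theorem on an unbounded domain, with arbitrary damping, in which the number of Brownian motions is independent of the parameters.

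The proof has three ingredients. The first is a coupling in which a small shift of the noise cancels the compact part of the linearized flow. This idea appears in \cite{KNS20} for bounded noise and in the stable--compact criterion of Liu and Lu \cite{LL26} for white noise. As in \cite{LL26}, we combine it with the weak Harris argument of \cite{HMS11} and a distance of the type used in \cite{BKS20}. The criterion of \cite{LL26} assumes compact Lyapunov sublevel sets, a second-order Taylor bound, and almost sure density of the range of the Malliavin derivative. The version needed here uses only asymptotic compactness, $C^1$ regularity, and density with high probability. It is also stable under perturbations of the noise, which leads to (a).

The second ingredient is the density of that range. As in \cite{MP06}, we take quadratic covariations along the adjoint equation. For a polynomial nonlinearity this process ends with constant vector fields. For $|u|^qu$ it does not end, and it breaks down at the zeros of $u$. We wait until $u$ has no zeros on the support of $g$, deduce that a certain analytic function of a real shift $u+sg$ is constant, and recover constant vector fields as $s\to+\infty$. The asymmetry (G1) then makes the adjoint state vanish on an open set, and unique continuation finishes the argument. The third ingredient is controllability by large, rapidly oscillating controls, in the spirit of \cite{AS05,GHM18}.

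Some questions remain open. We do not treat $\alpha_1=0$ with $2<q\le4$, where we lack the second bound in \eqref{moments}. We do not describe all the profiles that give mixing. In particular, if $g_j$ and $h$ are all even, then the even functions are invariant and our proof of (b) does not apply. The constants $C,\kappa,N$ are not explicit.

Section \ref{S1} reduces the Main Theorem to recurrence and squeezing properties and constructs the coupling. Section \ref{S2} contains the results on controllability and on the linearized equation. Recurrence and squeezing are proved in Section \ref{S3}, and the Appendix collects the auxiliary lemmas.

\subsubsection*{Notation}
We write $\|\cdot\|$ for the norm of $H$ and for operator norms, $B(v,r)$ for open balls in $H$, and $H^s=H^s(\R;\C)$. The space $C_0$ consists of the continuous functions vanishing at infinity, with the norm $\|\cdot\|_\infty$, and $Y=H\cap C_0$. The norm $\|f\|_{\lip}$ is the sum of $\sup|f|$ and the Lipschitz constant of $f$, and $\|\cdot\|^*_{\mathcal L}$ is the dual metric on probability measures. For a continuous $d:H\times H\to\R_+$, we denote by $W_d(\lambda,\lambda')$ the minimum of $\E d$ over all couplings of $\lambda$ and $\lambda'$. Derivatives of maps $\C\to\C$ are real derivatives, and $\Delta_\e f(t)=f(t+\e)-f(t)$.

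\section{Main result and construction of a coupling}\label{S1}

Set
\[
L=\nu\partial_{xx}-a,\qquad F(u)=\alpha|u|^qu,\qquad \II f(t)=\int_0^te^{(t-s)L}f(s)\,\dd s,
\]
and $X_T=C([0,T];H)\cap L^2(0,T;H^1)$. Equation \eqref{cgl} with $u_0=v$ is understood as
\begin{equation}\label{mild}
u=e^{tL}v+\II\big(h-F(u)\big)+z,
\end{equation}
where $z(t)=\sum_j\int_0^te^{(t-s)L}g_j\,\dd\beta_j(s)$. We recall some standard facts about $z$; see \cite{DZ14}. It satisfies $\E\|z\|_{X_T}^2\le C\|\bg\|^2$, and its paths are continuous in $H^s$ for $s<1$, hence in $Y$. Its law $\mm_T^\bg$ is a centered Gaussian measure on $X_T$, weakly continuous in $\bg$. For $\theta\in L^2(0,T;\HH)$, the function $\II\theta$ lies in the Cameron--Martin space of $\mm_T^\bg$, with norm at most that of $\theta$. In particular:
\begin{itemize}
\item every open subset of $X_T$ containing such a function $\II\theta$ has positive measure;
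\item if $\WW\subset H\times X_T$ is open, then $\mm_T^\bg\{z:(v,z)\in\WW\}$ is lower semicontinuous in $(v,\bg)$.
\end{itemize}
Put $G_u(s,t)=|\alpha|(1+q)\int_s^t\|u(r)\|_\infty^q\,\dd r$. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{L:wp}
{\rm(i)} The set $\UU_T$ of pairs $(v,z)\in H\times X_T$ for which \eqref{mild} has a solution $u\in X_T$ is open. The solution is unique and is a $C^1$ function of $(v,z)$. Two solutions with the same $z$ satisfy
\begin{equation}\label{lip}
\|u(t)-u'(t)\|\le e^{-a(t-s)+G_u(s,t)+G_{u'}(s,t)}\|u(s)-u'(s)\|,\qquad s\le t.
\end{equation}

{\rm(ii)} For any $v\in H$, we have $(v,z)\in\UU_T$ for $\mm^\bg_T$-almost every $z$, and also for $z=\II\theta$ with $\theta\in L^2(0,T;H)$. In both cases $u\in C((0,T];Y)$, and $u\in C([0,T];Y)$ if $v\in Y$.

{\rm(iii)} There are $K_0\ge1$ and $\gamma_0\in(0,1]$, uniform for bounded $\|\bg\|$, such that for $0<\gamma\le\gamma_0$ and $t\ge0$,
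\begin{equation}\label{moments}
\E e^{\gamma\|u(t)\|^2}\le e^{\gamma(e^{-at}\|v\|^2+K_0)},\qquad \E e^{\gamma G_u(0,t)}\le e^{\gamma K_0(\|v\|^2+t)}.
\end{equation}
\end{lemma}

We write $S_T(v,z)=u(T)$ and denote by $P_t^\bg(v,\cdot)$, or $P_t(v,\cdot)$, the transition function. It is weakly continuous in $(t,v,\bg)$. By Jensen's inequality,
\begin{equation}\label{lyap}
\E\|u(t)\|^2\le e^{-at}\|v\|^2+K_0.
\end{equation}

\begin{lemma}\label{L:ac}
For any $\bg^0\in\ell^2(H)$ and $\e>0$, there is a compact set $\KK\subset H$ with the following property. For each open set $\OO\supset\KK$, there are $t_0$ and a neighborhood of $\bg^0$ in which
\[
P_t^\bg(v,\OO)\ge1-\e\qquad\text{for all $v\in H$ and }t\ge t_0+a^{-1}\log(1+\|v\|^2).
\]
\end{lemma}

We identify a tuple $\Gamma\in H^k$ with a linear map $\R^k\to H$. Let $\WW_T(\Gamma)$ be the open set of pairs $(v,z)\in\UU_T$ for which some bounded linear map $R:H\to L^2(0,T;\R^k)$ satisfies
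\[
\|D_vS_T(v,z)+D_zS_T(v,z)\,\II\,\Gamma R\|<e^{-aT/2}.
\]
We consider two conditions on $\bg$. The second refers to a family $\mathcal F$ of tuples.
\begin{itemize}
\item[\bf(R)] For any $\varrho,r>0$, there are $t>0$ and $w\in H$, $\|w\|\le1$, such that for each $v$ with $\|v\|\le\varrho$ some step function $\theta:[0,t]\to\HH$ gives $S_t(v,\II\theta)\in B(w,r)$.
\item[\bf(S)] For any compact $\KK\subset H$ and $\e>0$, there are $\Gamma\in\mathcal F$ and $T\ge1$ such that
\begin{equation}\label{S}
\mm_T^\bg\{z:(v,z)\in\WW_T(\Gamma)\}>1-\e\qquad\text{for all }v\in\KK.
\end{equation}
\end{itemize}

\begin{theorem}\label{T}
\begin{enumerate}
\item {\rm(Recurrence.)} Let $\bg^0$ satisfy {\rm(R)} and let $r>0$. There is $w$, $\|w\|\le1$, such that for every $\bg$ near $\bg^0$ and every $\varrho>0$,
\begin{equation}\label{rec}
\inf_{\|v\|\le\varrho}P_t^\bg(v,B(w,r))>0\qquad\text{for all large }t.
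\end{equation}
\item {\rm(Exponential squeezing.)} Let $\bg^0$ satisfy {\rm(S)}. There are $\Gamma^0\in\mathcal F$ and a neighborhood $\NN$ of $(\bg^0,\Gamma^0)$ with the following property. For each $M$, there are $t_1,\Lambda>0$ and $\gamma,\delta\in(0,1)$ such that the function
\[
d(v,v')=1\wedge\Big(\delta^{-1}\|v-v'\|\,e^{\Lambda(\|v\|^2+\|v'\|^2)}\Big)^\gamma
\]
satisfies
\begin{equation}\label{sq}
W_d\big(P_{t_1}^\bg(v,\cdot),P_{t_1}^\bg(v',\cdot)\big)\le(1-\gamma/2)\,d(v,v')\qquad\text{if }d(v,v')<1,
\end{equation}
whenever $(\bg,\Gamma)\in\NN$ and the entries of $\Gamma$ lie in the space $\HH$ associated with $\bg$ and have $\HH$-norm at most $M$.
\end{enumerate}
\end{theorem}

Conditions (R) and (S) are verified in Section \ref{S2}. The main case is
\begin{equation}\label{nonmon}
q^2\alpha_2^2>4(1+q)\alpha_1^2.
\end{equation}

\begin{proposition}\label{P:R}
Condition {\rm(R)} holds in each of the following cases:
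\begin{enumerate}
\item[\rm(i)] the distance in $H$ from $h$ to $\HH$ is less than a constant $r_0(a,\nu,\alpha,q)>0$;
\item[\rm(ii)] \eqref{nonmon} holds, and $h=0$ a.e.\ on $\{g_*=0\}$ for some $g_*\in\HH\cap H^2$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{P:S}
Condition {\rm(S)} holds in each of the following cases:
\begin{enumerate}
\item[\rm(i)] $\bg$ is arbitrary and $\mathcal F=\{(e_1,\ldots,e_N):N\ge1\}$, where $\{e_j\}$ is an orthonormal basis of $H$;
\item[\rm(ii)] \eqref{nonmon} holds and $\mathcal F=\{g\}$, where $g\in\HH$ is admissible.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of the Main Theorem]
{\it Step 1: the weak Harris argument {\rm\cite{HMS11}}.} Suppose that \eqref{sq} holds for some $\bg$ and $d$. Choose $r=r(d)\le1$ so that $d\le1/2$ on $B(w,r)\times B(w,r)$ whenever $\|w\|\le1$, and suppose that \eqref{rec} holds with this $r$. We show that \eqref{cgl} is exponentially mixing.

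Optimal couplings can be chosen measurably \cite[Corollary 5.22]{V09}, so bounds on $W_d$ can be iterated. Since $d\le1$, inequality \eqref{sq} persists when $t_1$ is replaced by a multiple $t_2$. Take $t_2$ so large that $e^{-at_2}\le1/4$ and \eqref{rec} holds at time $t_2$ for $\varrho^2=8K_0$. Write $\nn=\|v\|^2+\|v'\|^2$. Using independent solutions when $d(v,v')=1$, we find $\vartheta<1$ such that
\[
W_d\big(P_{t_2}(v,\cdot),P_{t_2}(v',\cdot)\big)\le\vartheta\,d(v,v')\qquad\text{if $d(v,v')<1$ or $\nn\le8K_0$}.
\]
Let $\tilde d=(d(1+\varkappa\nn))^{1/2}$, where $\varkappa>0$ satisfies $\vartheta(1+2\varkappa K_0)<1$. For these two measures, \eqref{lyap} and the Cauchy--Schwarz inequality give
\[
W_{\tilde d}^2\le W_d\cdot\Big(1+\frac{\varkappa\nn}4+2\varkappa K_0\Big)\le\max\Big\{\vartheta(1+2\varkappa K_0),\frac{1+4\varkappa K_0}{1+8\varkappa K_0}\Big\}\,\tilde d(v,v')^2
\]
for all $v,v'$. We iterate this, and use \eqref{lyap} and $\tilde d\ge1\wedge\|v-v'\|$, to obtain
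\begin{equation}\label{two}
\|P_t(v,\cdot)-P_t(v',\cdot)\|_{\mathcal L}^*\le Ce^{-\kappa t}(1+\|v\|+\|v'\|),\qquad t\ge0.
\end{equation}
By \eqref{two} and \eqref{lyap}, $P_t(0,\cdot)$ is Cauchy as $t\to\infty$ and converges exponentially to a measure $\mu$, which is stationary by the Feller property. The mixing estimate follows from \eqref{two}, and uniqueness follows by dominated convergence.

{\it Step 2: the monotone case.} For $\lambda\in\C\setminus\{0\}$ we have $F(\lambda w)=|\lambda|^q\lambda F(w)$. Hence
\begin{equation}\label{gauge}
F'(\lambda)(\lambda w)=|\lambda|^q\lambda\,\mathsf Aw,\qquad\mathsf Aw:=F'(1)w=\alpha(w+q\re w).
\end{equation}
For $w=w_1+iw_2$,
\[
\re(\bar w\,\mathsf Aw)=\alpha_1\big((1+q)w_1^2+w_2^2\big)+q\alpha_2w_1w_2.
\]
If \eqref{nonmon} fails, this form is non-negative and $F$ is monotone. Solutions with the same noise then approach each other at the rate $e^{-at}$, and \eqref{two} holds for every $\bg$. From now on we assume \eqref{nonmon}.

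{\it Step 3.} Part (b) follows from Step 1, Theorem \ref{T}, and case (ii) of the two propositions.

For (c), Proposition \ref{P:S}(i) and Theorem \ref{T} give, for each $b^0\in\mathcal B$, an integer $N(b^0)$ and a neighborhood of $b^0$ in which \eqref{sq} holds, with some $d$, as soon as $b_j\ne0$ for $j\le N(b^0)$. Cover $\mathcal B$ by finitely many of these neighborhoods and let $N$ be the largest of the corresponding integers. Enlarge $N$ so that $h$ is at distance less than $r_0$ from the span of $e_1,\ldots,e_N$. Then (R) holds as well, and Step 1 applies.

For (a), note that admissible functions are dense in $H$. Indeed, let $f\in C_c^\infty$. Take a smooth $\chi\ge0$ that equals $1$ on the support of $f$ and is positive exactly on a bounded interval, and a small $\lambda\in\C\setminus f(\R)$. Then $(f-\lambda)\chi$ is close to $f$ and satisfies (G2). Inserting a tall asymmetric peak into its modulus on a very short interval gives (G1).

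Now let $\mathcal A\subset H$ be open and non-empty, and choose an admissible $g\in\mathcal A$. Apply Theorem \ref{T}(2) to $\bg^0=(g,g_2,\ldots)$, with $\Gamma=g_1$ and $M=1$. We obtain one function $d$ for which \eqref{sq} holds for all $g_1$ in a neighborhood $\mathcal A'\subset\mathcal A$ of $g$. For all but countably many small $s$, the function $g_*=g+se^{-x^2}\in\mathcal A'$ is non-zero a.e. By Proposition \ref{P:R}(ii) and Theorem \ref{T}(1), inequality \eqref{rec} holds with $r=r(d)$ for all $g_1$ near $g_*$. Thus $\mathcal A$ contains a non-empty open set of profiles for which \eqref{cgl} is exponentially mixing.
\end{proof}

We end this section with the coupling used in the proof of Theorem \ref{T}.

\begin{lemma}\label{L:coup}
Suppose that \eqref{S} holds for some $\bg^0,\Gamma^0,T,\KK,\e$. There are an open set $\OO\supset\KK$, a number $\delta_0>0$, and a neighborhood $\NN$ of $(\bg^0,\Gamma^0)$ with the following property. Let $(\bg,\Gamma)\in\NN$, and let the entries of $\Gamma$ have $\HH$-norm at most $M$. For all $v,v'\in H$, there are random variables $z,z'$ with law $\mm_T^\bg$ and a partition into events $\mathsf C,\mathsf S,\mathsf F$, depending measurably on $(v,v')$, such that
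\begin{gather*}
\|S_T(v,z)-S_T(v',z')\|\le e^{-aT/2}\|v-v'\|\ \text{ on }\mathsf C,\qquad z=z'\ \text{ on }\mathsf S,\\
\pP(\mathsf F)\le C_M\|v-v'\|,\qquad\pP(\mathsf S)\le\e\ \text{ if $v\in\OO$ and $\|v-v'\|\le\delta_0$}.
\end{gather*}
\end{lemma}

\begin{proof}
Fix $v_0\in\KK$ and a compact set $Q\subset X_T$ with $\mm_T^{\bg^0}(Q)>1-\e$ and $\{v_0\}\times Q\subset\WW_T(\Gamma^0)$. Since $S_T$ is $C^1$, each $z_0\in Q$ has an operator $R$ such that
\begin{equation}\label{mvt}
\|S_T(v',z+\II\Gamma R(v'-v))-S_T(v,z)\|\le e^{-aT/2}\|v'-v\|
\end{equation}
for $(v,v',z,\Gamma)$ near $(v_0,v_0,z_0,\Gamma^0)$. By compactness, there are finitely many operators $R_i$ and Lipschitz functions $\chi_i\ge0$ on $X_T$ with the following properties. First, $\sum\chi_i\le1$, with equality on $Q$. Second, \eqref{mvt} holds with $R_i$ when $\chi_i(z)>0$ and $(v,v',\Gamma)$ is near $(v_0,v_0,\Gamma^0)$. For $\bg$ near $\bg^0$, the measure $\mm=\mm_T^\bg$ satisfies $\int\sum\chi_i\,\dd\mm>1-\e$.

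Let $v,v'$ be near $v_0$ and put $y_i=\II\Gamma R_i(v'-v)$. Draw $z$ from $\mm$. Then set $\tilde z=z+y_i$ with probability $\chi_i(z)$, and $\tilde z=z$ with the remaining probability. For measurable $|f|\le1$,
\[
\Big|\E f(\tilde z)-\int f\,\dd\mm\Big|\le\sum_i\Big(C\|y_i\|_{X_T}+\Big|\int\big[(\chi_if)(z+y_i)-(\chi_if)(z)\big]\mm(\dd z)\Big|\Big).
\]
By the Cameron--Martin formula, the right-hand side is at most $C_M\|v-v'\|$, and the law of $\tilde z$ has a density $\rho$ with respect to $\mm$ that is jointly measurable with $(v,v')$. With probability $1\wedge\rho(\tilde z)^{-1}$, set $z'=\tilde z$. Otherwise draw $z'$ from the normalization of $(1-\rho)^+\mm$, and call this event $\mathsf F$. Then $z'$ has law $\mm$, and $\pP(\mathsf F)$ is the total variation distance between $\rho\,\mm$ and $\mm$. Split the complement of $\mathsf F$ into $\mathsf C$, where an index $i$ was drawn, and $\mathsf S$, where none was.

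Finitely many balls around such points $v_0$ cover $\KK$. This defines $\OO$, $\delta_0$, and $\NN$. If $v\notin\OO$ or $\|v-v'\|>\delta_0$, we take $z'=z$ and let $\mathsf S$ be the whole probability space.
\end{proof}

\section{Stability of solutions}\label{S2}

In this section we prove Propositions \ref{P:R} and \ref{P:S}. Inequality \eqref{nonmon} is assumed everywhere except in the proofs of their cases (i). For $g\in H^1$, let $\mathcal G(g)$ be the space of all functions in $H$ of the form $f(|g|)g$, with $f:\R_+\to\C$ Borel. We view $F'(g)$ as a bounded operator on $H$, acting pointwise.

\begin{lemma}\label{L:cyc}
The functions $F'(g)^ng$, $n\ge0$, belong to $H^1$, and their real span is dense in $\mathcal G(g)$.
\end{lemma}

\begin{proof}
By \eqref{gauge}, $F'(g)^ng=|g|^{nq}g\,\mathsf A^n1\in H^1$. The discriminant of the characteristic polynomial of $\mathsf A$ is $q^2\alpha_1^2-4(1+q)\alpha_2^2$. It is negative, by \eqref{nonmon} and the inequality $q^2\le4(1+q)$. So $\mathsf A$ has a non-real eigenvalue $\lambda$. Let $\Theta$ be the real-linear automorphism of $\C$ with $\Theta1=1$ and $\Theta\lambda=\mathsf A1$. By the Cayley--Hamilton theorem, $\mathsf A^n1=\Theta(\lambda^n)$. Hence
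\[
P(F'(g))g=g\,\Theta\big(P(\lambda|g|^q)\big)
\]
for every real polynomial $P$.

Let $b=\|g\|_\infty^q$. The compact set $[0,\lambda b]\cup[0,\bar\lambda b]$ has empty interior and connected complement. By Mergelyan's theorem \cite[Theorem 20.5]{R87}, every continuous function on it is a uniform limit of polynomials. Replacing $P(w)$ by $\frac12(P(w)+\overline{P(\bar w)})$, we see that real polynomials approximate, on $[0,\lambda b]$, every continuous complex function vanishing at $0$. The closed span therefore contains $f(|g|)g$ for all continuous $f$ with $f(0)=0$. These functions are dense in $\mathcal G(g)$.
\end{proof}

\subsection{Controllability}

We replace $\eta$ in \eqref{cgl} by a step function $\theta$ with values in $\HH$, and call the solutions with $\theta=0$ \emph{free}. For $t\ge0$, write $v\to_tw$ if, for every $\e>0$, some control brings $v$ into $B(w,\e)$ at a time within $\e$ of $t$. This relation is closed in $(t,w)$. By continuity with respect to the initial data, $v\to_tw$ and $w\to_sw'$ imply $v\to_{t+s}w'$.

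\begin{lemma}\label{L:fast}
Let $g\in\HH\cap H^2$. For all $v\in H$, $\zeta\in\mathcal G(g)$, and $\tau\ge0$,
\[
v\to_0v+\zeta,\qquad v\to_0e^{-\tau\alpha|g|^q}v.
\]
\end{lemma}

\begin{proof}
Call a continuous map $\Phi:H\to H$ \emph{fast} if $v\to_0\Phi(v)$ for all $v$. Compositions and continuous pointwise limits of fast maps are fast. Since free solutions belong to $H^1$ at almost all times, it is enough to check the definition for $v\in H^1$. Let $\mathcal E$ be the closed subspace of those $\zeta\in H$ for which the translations by all real multiples of $\zeta$ are fast. Using the control $sg/\delta$ on $[0,\delta]$ and letting $\delta\to0$, we see that $g\in\mathcal E$.

{\it Step 1: if $\zeta\in\mathcal E\cap H^2$, then $e^{-\tau F'(\zeta)}$ is fast.} Let $M$ be large and $\delta=\tau M^{-q}$. Let $s(t)$ take the values $1$ and $-1$ alternately on $k$ equal subintervals of $[0,\delta]$. Consider the continuous solution of
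\[
\partial_ty=Ly+h+MsL\zeta-F(y+Ms\zeta),\qquad y(0)=v\in H^1.
\]
The function $y+Ms\zeta$ is a free solution on each subinterval, and its jumps are multiples of $\zeta$. Hence $v\to_\delta y(\delta)$. Since $F'$ is even and homogeneous,
\[
F(y+Ms\zeta)=sM^{q+1}F(\zeta)+M^q\int_0^1F'(s\zeta+\lambda y/M)y\,\dd\lambda,
\]
and the last integral tends to $F'(\zeta)y$ in $Y$ as $M\to\infty$, uniformly for $y$ in bounded subsets of $Y$.

Put $\zeta_M=ML\zeta-M^{q+1}F(\zeta)\in H$. For fixed $M$, we have $\II(s\zeta_M)\to0$ in $C([0,\delta];H^1)$ as $k\to\infty$. Indeed, this follows by integration by parts if $\zeta_M$ is smooth, and in general by the bound $\|\II f(t)\|_{H^1}\le C\sqrt t\sup\|f\|$. So we can choose $k=k(M)$ such that $\II(h+s\zeta_M)\to0$ uniformly in $Y$ as $M\to\infty$. As a function of $\sigma=M^qt\in[0,\tau]$, and as long as it stays bounded in $Y$, the solution satisfies
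\[
y(\sigma)=v-\int_0^\sigma e^{(\sigma-r)M^{-q}L}F'(\zeta)y(r)\,\dd r+o(1)\qquad\text{in }Y.
\]
The semigroup $e^{tL}$ is bounded and strongly continuous on $Y$, so $e^{-\sigma F'(\zeta)}v$ satisfies the same relation. Gronwall's inequality shows that the difference tends to zero uniformly on $[0,\tau]$. This proves the claim.

{\it Step 2.} Let $\zeta\in\mathcal E$ and $s\in\R$. Translate by $s\zeta/\tau$, apply $e^{-\tau F'(g)}$, and translate back. The resulting fast map is
\[
v\mapsto e^{-\tau F'(g)}v+s\tau^{-1}\big(e^{-\tau F'(g)}-1\big)\zeta.
\]
It tends to $v\mapsto v-sF'(g)\zeta$ as $\tau\to0$. Hence $\mathcal E$ is invariant under $F'(g)$, and $\mathcal G(g)\subset\mathcal E$ by Lemma \ref{L:cyc}. In particular, $ig\in\mathcal E\cap H^2$. By \eqref{gauge}, $F'(g)+F'(ig)=(2+q)\alpha|g|^q$. Step 1 and the Lie product formula now give the second assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:R}]
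(i) Take a constant control $\theta$ with $\|h+\theta\|<r_0$. The energy inequality gives $\|u(t)\|^2+\int_t^{t+1}\|\partial_xu\|^2\dd s\le Cr_0^2$ for large $t$, uniformly in $\|v\|\le\varrho$. Since $\|u\|_\infty^4\le\|u\|^2\|\partial_xu\|^2$, it follows that $G_u(t,t+1)\le Cr_0^q$. Choose $r_0$ so that $Cr_0^2\le1$ and $Cr_0^q\le a/4$. By \eqref{lip}, the image of the ball $\|v\|\le\varrho$ at a large time lies in the unit ball, and its diameter tends to zero.

(ii) Free solutions with $\|u(0)\|\le\varrho$ are bounded in $X_1$, hence in $L^4(0,1;C_0)$. For $\phi\in H^2$ we have $|\langle F(u),\phi\rangle|\le C_\phi(\|u\|+\|u\|_\infty^3\|u\|^2)$. Therefore $|\langle u(t)-u(0),\phi\rangle|\le Ct^{1/4}$ for $t\le1$. Let $\e>0$. Approximating $h$ by such a $\phi$, we find $\delta>0$ for which all these solutions satisfy
\[
|\langle u(t)-u(0),h\rangle|\le\e,\qquad 0\le t\le\delta.
\]

Let $\|v\|\le\varrho$. The mean of $e^{-\tau\alpha|g_*|^q}$ over $\tau\in[0,\tau_0]$ tends boundedly to $\I_{\{g_*=0\}}$ as $\tau_0\to\infty$, and $h$ vanishes on that set. So for some $\tau\ge0$, the function $\tilde v=e^{-\tau\alpha|g_*|^q}v$ satisfies $\langle\tilde v,h\rangle\le\e$. Moreover $\|\tilde v\|\le\|v\|$, and $v\to_0\tilde v$ by Lemma \ref{L:fast}. The free solution issued from $\tilde v$ obeys $\frac{\dd}{\dd t}\|u\|^2\le-2a\|u\|^2+4\e$ on $[0,\delta]$. Thus $v\to_\delta v_1$, where
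\[
\|v_1\|^2\le e^{-2a\delta}\|v\|^2+(1-e^{-2a\delta})\,2\e/a.
\]
Take $2\e/a<\varrho^2\wedge(r^2/4)$ and iterate. For some $n$ independent of $v$, we get $v\to_{n\delta}v_n$ with $\|v_n\|<r/2$. Free solutions satisfy $\|u(t)\|\le\|u(0)\|+t\|h\|$. Hence (R) holds with $w=0$ and any $t$ slightly larger than $n\delta$.
\end{proof}

For the rest of the section, $g\in\HH$ is admissible. For $U_1,U_2\in\C\setminus\{0\}$, let
\[
\mathcal D(U_1,U_2)=\det\big(F''(U_1)(1,\cdot)-F''(U_2)(1,\cdot)\big)
\]
be the determinant of the indicated real-linear map of $\C$. This function is real-analytic on a connected set. Since $F''$ is odd and $F''(1)(1,\cdot)=q\mathsf A$, we have $\mathcal D(1,-1)=\det(2q\mathsf A)\ne0$. So the zero set of $\mathcal D$ is nowhere dense. Let $\VV$ be the open set of functions $w\in Y$ such that:
\begin{itemize}
\item[\bf(V1)] the numbers $U_k=w(x_k)/g(x_k)$ are non-zero and $\mathcal D(U_1,U_2)\ne0$;
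\item[\bf(V2)] if $q\notin\{2,4\}$, then $\re(w\bar\omega)>0$ on $[x_-,x_+]$.
\end{itemize}

\begin{lemma}\label{L:good}
For every $v\in H$, there are $t\ge0$ and $w\in\VV$ with $v\to_tw$.
\end{lemma}

\begin{proof}
We may assume that $v\in H^1$. For small $t>0$, put
\[
\zeta_t=\lambda_0\,\omega\,\I_{(x_-,x_+)}+\Big(\lambda_1+\lambda_2\cos\frac{|g|-c}{\sqrt t}\Big)g\ \in\mathcal G(g),
\]
where $\lambda_0\ge0$ and $\lambda_1,\lambda_2\in\C$. If $q\in\{2,4\}$, we omit the first term and everything that concerns $x_\pm$. Let $w_t\in Y$ be the value at time $t$ of the free solution issued from $v+\zeta_t$. By Lemma \ref{L:fast}, $v\to_tw_t+sg$ for all $s\in\R$.

The initial data are bounded in $H\cap L^\infty$, so Duhamel's formula gives $\|w_t-e^{tL}(v+\zeta_t)\|_\infty\to0$. The kernel of $e^{tL}$ is $e^{-at}t^{-1/2}K(x/\sqrt t)$, where $K$ is even and integrable and $\int K(y)\cos(my)\,\dd y=e^{-\nu m^2}$. By dominated convergence, as $t\to0$,
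\[
w_t(x_\pm)\to v(x_\pm)+\frac{\lambda_0}2\,\omega(x_\pm),\qquad
\frac{w_t(x_k)}{g(x_k)}\to\frac{v(x_k)}{g(x_k)}+\frac{\lambda_0}c+\lambda_1+\lambda_2e^{-\nu m_k^2}.
\]
Choose $\lambda_0>2\|v\|_\infty$. By (G1), $e^{-\nu m_1^2}\ne e^{-\nu m_2^2}$, so $\lambda_1,\lambda_2$ can be chosen to give the last two limits any prescribed values. We may therefore fix $t$ so that $\re(w_t\bar\omega)>0$ at $x_\pm$, and the numbers $U_k=w_t(x_k)/g(x_k)$ have positive real parts and satisfy $\mathcal D(U_1,U_2)\ne0$. Then $w_t+sg$ satisfies (V2) for all large $s$. The function $s\mapsto\mathcal D(U_1+s,U_2+s)$ is analytic on $[0,\infty)$ and non-zero at $0$. Hence (V1) holds for some arbitrarily large $s$.
\end{proof}

\subsection{Stabilization of the linearized equation}

Let $J_{s,t}$ be the propagator of $\partial_tw=Lw-F'(u)w$. Then
\[
D_vS_T=J_{0,T},\qquad D_zS_T\,\II\theta=\int_0^TJ_{s,T}\theta(s)\,\dd s.
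\]

\begin{proposition}\label{P:dense}
Fix $v\in H$ and $T>0$. The following holds almost surely. If $u(t)\in\VV$ for some $t\in(0,T)$, then the vectors $\int_0^T\theta(s)J_{s,T}g\,\dd s$, $\theta\in L^2(0,T;\R)$, are dense in $H$.
\end{proposition}

\begin{proof}
Write $g=\sum c_jg_j$ and $\beta=\sum c_j\beta_j$. Fix a path for which $u\in C((0,T];Y)$ and the conclusions of Lemma \ref{L:cov} hold. The rest of the argument is deterministic. Let $p_T$ be orthogonal to all the above vectors and put $p(t)=J_{t,T}^*p_T$. Then
\begin{equation}\label{adj}
-\partial_tp=L^*p-F'(u)^*p,\qquad\langle p(t),g\rangle=0\quad\text{for all }t.
\end{equation}
We must show that $p_T=0$.

Choose a compact interval $I\subset(0,T)$ in a neighborhood of which $u(t)\in\VV$. The potential in \eqref{adj} is bounded away from $t=0$. By maximal regularity, $p$ belongs to $H^1(I';H)\cap L^2(I';H^2)$, and hence to $C(I';H^1)$, for every compact interval $I'\subset(0,T)$. Consequently,
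\begin{equation}\label{zeroqv}
\frac1\e\int_I\|\Delta_\e p\|_{H^1}^2\dd t\le\Big\|\frac{\Delta_\e p}\e\Big\|_{L^2(I;H)}\|\Delta_\e p\|_{L^2(I;H^2)}\to0\qquad\text{as }\e\to0.
\end{equation}
Let $\mathcal Z$ be the closed subspace of all $\zeta\in H$ such that $\langle p(t),\zeta\rangle=0$ on $I$.

{\it Step 1: covariations.} Let $\zeta\in\mathcal Z\cap H^1$ vanish on $\{g=0\}$. Put
\[
\Theta_k(w)=F^{(k+1)}(w)(g,\ldots,g,\zeta),\qquad\Phi_k(t)=\langle p(t),\Theta_k(u(t))\rangle,\qquad k\ge0.
\]
These are well defined: either $F$ is a polynomial, or, by (V2), the values of $u$ on the support of $g$ lie in a compact subset of $\C\setminus\{0\}$. We claim that
\begin{equation}\label{brackets}
\Phi_k=0\ \text{ on $I$ for all }k\ge1.
\end{equation}
Since $p$, $g$, and $\zeta$ are bounded functions, Taylor's formula gives
\[
\Delta_\e\Phi_k=\langle p,\Theta_k'(u)\Delta_\e u\rangle+O\big(\|\Delta_\e p\|+\|\Delta_\e u\|^2\big)
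\]
uniformly on $I$. Let $\phi$ be continuous and supported in the interior of $I$. Multiply this relation by $\e^{-1}\phi\,\Delta_\e\beta$, integrate, and let $\e\to0$ along the sequence of Lemma \ref{L:cov}. The error terms vanish in the limit by \eqref{zeroqv}, the bound in that lemma, and the uniform continuity of $\beta$. Since $\Theta_k'(u)g=\Theta_{k+1}(u)$, the lemma with $\Psi=\phi\,\Theta_k'(u)^*p$ yields
\[
\frac1\e\int_I\phi\,\Delta_\e\Phi_k\,\Delta_\e\beta\,\dd t\to\int_I\phi\,\Phi_{k+1}\,\dd t.
\]
Differentiating $\langle p,\zeta\rangle=0$ gives $\Phi_0=\langle L^*p,\zeta\rangle$, which is a bounded linear functional of $p\in H^1$. For $k=0$, the left-hand side therefore tends to zero by \eqref{zeroqv}. So $\Phi_1=0$, and \eqref{brackets} follows by induction.

{\it Step 2: analytic continuation.} Fix $t\in I$. The function
\[
s\mapsto\langle p(t),F'(u(t)+sg)\zeta\rangle
\]
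is real-analytic on $[0,\infty)$. This is clear if $F$ is a polynomial. Otherwise, (V2) ensures that $u(t)+sg$ has no zeros on $[x_-,x_+]$ for $s\ge0$. By \eqref{brackets}, all derivatives of this function vanish at $s=0$, so it is constant. Divide it by $s^q$ and let $s\to+\infty$. Since $s^{-q}F'(u+sg)=F'(g+u/s)$, we obtain $\langle p(t),F'(g)\zeta\rangle=0$. Thus $F'(g)\zeta\in\mathcal Z$. Starting from $\zeta=g$ and using Lemma \ref{L:cyc}, we conclude that $\mathcal G(g)\subset\mathcal Z$.

{\it Step 3: separation of the two branches.} The function $g$ is $C^1$ and tends to zero at infinity. By (G1), for $b$ in a small interval $E$ around $c$, the equation $|g|=b$ has exactly two solutions $x_k(b)$, with non-zero slopes $m_k(b)$. For $t\in I$ and $b\in E$, set
\[
U_k=\frac{u(t,x_k(b))}{g(x_k(b))},\qquad P_k=\frac{p(t,x_k(b))\,\overline{g(x_k(b))}}{|m_k(b)|}.
\]
By (V1), we can shrink $E$ so that $U_k\ne0$ and $\mathcal D(U_1,U_2)\ne0$ on $I\times E$.

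Let $f\in C_c^1(E;\C)$ and $\zeta=f(|g|)g$. By Steps 1 and 2, $\langle p,\zeta\rangle=0$ and $\langle p,F''(u)(g,\zeta)\rangle=0$. Homogeneity gives $F''(gU)(g,gf)=|g|^qg\,F''(U)(1,f)$. Take $b=|g(x)|$ as the variable of integration in both identities. Since $f$ is arbitrary, we get
\[
P_1+P_2=0,\qquad\sum_{k=1}^2\re\big(\bar P_k\,F''(U_k)(1,w)\big)=0\quad\text{for all }w\in\C.
\]
Thus $P_1$ is orthogonal to the range of $F''(U_1)(1,\cdot)-F''(U_2)(1,\cdot)$, which is invertible. So $P_1=0$, which means that $p$ vanishes on $I\times x_1(E)$. Lemma \ref{L:uc} now gives $p_T=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:S}]
For $(v,z)\in\UU_T$,
\[
J_{0,T}-e^{TL}=-\int_0^Te^{(T-s)L}F'(u(s))J_{0,s}\,\dd s.
\]
For a.e.\ $s$, the coefficient $F'(u(s))$ is continuous and vanishes at infinity, so $e^{(T-s)L}F'(u(s))$ is compact. The norms of these operators are integrable. Testing on weakly null sequences shows that $J_{0,T}-e^{TL}$ is compact. Approximate it by an operator of finite rank, and recall that $\|e^{TL}\|\le e^{-aT}$. We find finitely many vectors in $H$ such that $(v,z)\in\WW_T(\Gamma)$ as soon as they are close enough to the range of $D_zS_T\,\II\Gamma$.

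We shall also use Dini's argument: an increasing sequence of lower semicontinuous functions that tends to $1$ pointwise eventually exceeds $1-\e$ on any given compact set.

(i) Take $T=1$. Since $\delta^{-1}\int_{1-\delta}^1J_{s,1}w\,\dd s\to w$ for each $w\in H$, the ranges corresponding to $\Gamma=(e_1,\ldots,e_N)$ have a dense union. So the open sets $\WW_1(e_1,\ldots,e_N)$ increase to $\UU_1$, and Dini's argument gives \eqref{S}.

(ii) Let $\pi_T(v)$ be the probability that $u(t)\in\VV$ for some $t\in(0,T)$, and let $\pi=\sup_T\pi_T$. By Proposition \ref{P:dense}, the left-hand side of \eqref{S} is at least $\pi_T(v)$.

The functions that spend a positive amount of time in $\VV$ form an open subset of $X_T$, because convergence in $X_T$ implies convergence in $Y$ at almost all times along a subsequence. Hence $\pi_T$ and $\pi$ are lower semicontinuous. The free solution issued from a point $w\in\VV$ lies in this open set, and so does the free solution issued from any point close to $w$ in $H$. By Lemma \ref{L:good}, every $v$ has a controlled trajectory that spends a positive amount of time in $\VV$. Therefore $\pi>0$ everywhere.

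It remains to prove that $\pi=1$. Let $\e>0$ and take $\KK$ from Lemma \ref{L:ac}. For some $p_0>0$, the open set $\OO=\{\pi>p_0\}$ contains $\KK$. By the Markov property and L\'evy's zero--one law, $\pi(u(k))\to0$ almost surely on the event that $\VV$ is never visited. On that event, $u(k)\notin\OO$ for all large integers $k$. Fatou's lemma and Lemma \ref{L:ac} give $1-\pi(v)\le\e$. Thus $\pi=1$, and Dini's argument completes the proof.
\end{proof}

\section{Proof of Theorem \ref{T}}\label{S3}

\subsection{Recurrence}

Take $\KK$ from Lemma \ref{L:ac} with $\e=1/2$. Apply (R) to a ball containing $\KK$, and let $t'$ and $w$ be the resulting time and center. Then $P_{t'}^{\bg^0}(v,B(w,r))>0$ for $v\in\KK$. By lower semicontinuity, there are $p_0>0$ and an open set $\OO\supset\KK$ such that $P_{t'}^\bg(v,B(w,r))\ge p_0$ for $v\in\OO$ and $\bg$ near $\bg^0$. Lemma \ref{L:ac} and the Markov property give
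\[
P_{t+t'}^\bg(v,B(w,r))\ge p_0/2\qquad\text{for }\|v\|\le\varrho,\quad t\ge t_0+a^{-1}\log(1+\varrho^2).
\]
This proves \eqref{rec}.

\subsection{Exponential squeezing}

All constants below are uniform for $(\bg,\Gamma)$ near $(\bg^0,\Gamma^0)$. For solutions $u,u'$ issued from $v,v'$, coupled in any way, and for $T\ge1$, write
\[
\nn_k=\|u(kT)\|^2+\|u'(kT)\|^2,\qquad G_k=G_u(kT,kT+T)+G_{u'}(kT,kT+T).
\]

{\it Step 1: choice of the constants.} By \eqref{moments} and the Markov property, for $\gamma=\gamma_0/K_0$,
\[
\E e^{\gamma G_u(s,s+T)}\le\exp\big(\gamma K_0(T+e^{-as}\|v\|^2+K_0)\big).
\]
A random variable $\xi\ge0$ satisfies $(\E\xi^2)^{1/2}\le1+\log\E e^\xi$, since $\log^2$ is concave on $[e,\infty)$. Therefore
\begin{equation}\label{L2}
\big(\E(aT/2+G_k)^2\big)^{1/2}\le C_1(T+e^{-ak}\nn_0),
\end{equation}
where $C_1$ does not depend on $T\ge1$.

Fix $\e>0$ with $C_1\sqrt{3\e}\le a/4$. Take, in this order, $\KK$ from Lemma \ref{L:ac}, $\Gamma^0$ and $T$ from (S), $\OO$ and $\delta_0$ from Lemma \ref{L:coup}, and $t_0$ from Lemma \ref{L:ac}. The two lemmas determine $\NN$. Put
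\[
C_2=C_1\big(T+t_0+a^{-1}+(1-e^{-a})^{-1}\big),\qquad\Lambda=\max\{4K_0,2C_2\},\qquad\gamma_1=\frac{\gamma_0}{4\Lambda}.
\]
Choose $n$ so large that $e^{-anT}\le1/2$ and $aTn/4\ge C_2+2\Lambda K_0+2$. Set $t_1=nT$ and $\bar G=\sum_{k<n}G_k$. By \eqref{moments} and H\"older's inequality, for $\gamma\le\gamma_1$,
\begin{equation}\label{holder}
\E e^{\gamma(\bar G+\Lambda\nn_n)}\le\exp\Big(\gamma\big(2K_0t_1+2\Lambda K_0+\tfrac34\Lambda\nn_0\big)\Big).
\end{equation}
The numbers $\gamma\le\gamma_1$ and $\delta$ are chosen below. Assume that $d(v,v')<1$, so that $\|v-v'\|<\delta$.

{\it Step 2: large initial data.} Let $\varrho=4\Lambda^{-1}(2K_0t_1+2\Lambda K_0+1)$ and suppose that $\nn_0\ge\varrho$. Use the same noise for both solutions. By \eqref{lip} and \eqref{holder},
\[
\E\,d(u(t_1),u'(t_1))\le d(v,v')\,\E e^{\gamma(\bar G+\Lambda\nn_n-\Lambda\nn_0)}\le e^{-\gamma}d(v,v').
\]
This gives \eqref{sq}.

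{\it Step 3: bounded initial data.} Suppose that $\nn_0<\varrho$. On each interval $[kT,kT+T]$, $k<n$, apply Lemma \ref{L:coup} to the pair $(u(kT),u'(kT))$. Conditionally on the past, each of the two noises has law $\mm_T^\bg$. So $u$ and $u'$ have the laws of the solutions issued from $v$ and $v'$. Denote the three events at step $k$ by $\mathsf C_k,\mathsf S_k,\mathsf F_k$, and let $\Omega_k$ be the event that no $\mathsf F_j$ with $j<k$ occurs.

On $\Omega_k$ we have $\|u(kT)-u'(kT)\|\le e^{\bar G}\|v-v'\|$. By Lemma \ref{L:coup} and \eqref{holder},
\begin{equation}\label{fail}
\pP(\Omega_n^c)\le C\,\E\big(1\wedge e^{\bar G}\|v-v'\|\big)\le C\|v-v'\|^{\gamma_1},
\end{equation}
where $C$ does not depend on $\gamma$ or $\delta$. Similarly, if $kT\ge t_0+\nn_0/a$ and $\delta$ is small, then
\[
\pP(\Omega_k\cap\mathsf S_k)\le\e+\pP\{u(kT)\notin\OO\}+\pP\{e^{\bar G}\delta>\delta_0\}\le3\e.
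\]
There are at most $1+(t_0+\nn_0/a)/T$ other values of $k$. On $\Omega_n$ we have $\|u(t_1)-u'(t_1)\|\le e^Z\|v-v'\|$, where
\[
Z=-\frac{aTn}2+\sum_{k<n}\I_{\Omega_k\cap\mathsf S_k}\Big(\frac{aT}2+G_k\Big).
\]
The Cauchy--Schwarz inequality and \eqref{L2} yield $\E Z\le-aTn/4+C_2(1+\nn_0)$. By \eqref{lyap} and the choice of $\Lambda$ and $n$, the variable $\Xi=Z+\Lambda(\nn_n-\nn_0)$ satisfies $\E\,\Xi\le-2$.

Since $|\Xi|\le aTn+\bar G+\Lambda(\nn_n+\varrho)$, inequality \eqref{holder} bounds $\E e^{\gamma_1|\Xi|}$ independently of $\delta$. By Taylor's formula, we can fix a small $\gamma$, independent of $\delta$, such that
\[
\E e^{\gamma\Xi}\le1-2\gamma+C\gamma^2\le1-\gamma.
\]
Finally, $\|v-v'\|^{\gamma_1}\le\delta^{\gamma_1}d(v,v')$. Together with \eqref{fail}, this gives
\[
\E\,d(u(t_1),u'(t_1))\le d(v,v')\,\E e^{\gamma\Xi}+\pP(\Omega_n^c)\le(1-\gamma+C\delta^{\gamma_1})\,d(v,v').
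\]
Taking $\delta$ small enough, we obtain \eqref{sq}. This completes the proof of Theorem~\ref{T}.

\section{Appendix}

\subsection{Proof of Lemma \ref{L:wp}}

The inequality $\|u\|_\infty^2\le\|u\|\|\partial_xu\|$ shows that $X_T\subset L^4(0,T;C_0)$. Since $q\le4$, the map $u\mapsto F'(u)$ is continuous from $X_T$ to $L^1(0,T;L^\infty)$, and $F:X_T\to L^1(0,T;H)$ is $C^1$. The operator $\II:L^1(0,T;H)\to X_T$ is bounded. Estimate \eqref{lip} follows from Gronwall's inequality and
\[
|F(u)-F(u')|\le|\alpha|(1+q)(|u|^q+|u'|^q)|u-u'|.
\]
Thus $u\mapsto u+\II F(u)$ is injective on $X_T$. Its derivative is invertible, because a linear equation with a potential in $L^1(0,T;L^\infty)$ is uniquely solvable. The inverse function theorem gives (i).

On a short interval, the norm of $e^{tL}v+\II h+z$ in $L^4_tL^\infty_x$ is small, and the contraction principle gives a local solution. It can be continued as long as its $X_t$-norm stays bounded. Put
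\[
D(u)=a\|u\|^2+\nu_1\|\partial_xu\|^2+\alpha_1\|u\|_{L^{q+2}}^{q+2}.
\]
By It\^o's formula,
\[
\dd\|u\|^2+2D(u)\,\dd t=(2\langle u,h\rangle+\|\bg\|^2)\,\dd t+\dd M,\qquad\dd\langle M\rangle\le4\|\bg\|^2\|u\|^2\dd t,
\]
where $M$ is a local martingale. If $4\gamma\|\bg\|^2\le a$ and $K=2\|h\|^2/a+\|\bg\|^2$, it follows that
\begin{equation}\label{ito}
\dd\|u\|^2+D(u)\,\dd t\le K\,\dd t+\dd M-\tfrac\gamma2\,\dd\langle M\rangle.
\end{equation}
This excludes blow-up almost surely. For $z=\II\theta$, the deterministic energy inequality does the same.

The map $F$ is locally Lipschitz on $Y$, and $z,\II h\in C([0,T];Y)$. So \eqref{mild} can be solved locally in $Y$ from any time at which $u\in Y$, hence from almost any time. Since $G_u(0,T)<\infty$, Gronwall's inequality prevents blow-up in $Y$. This proves (ii).

Integrate \eqref{ito}, first with the factor $e^{a(s-t)}\le1$ and then without it. The exponential supermartingale bound gives
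\[
\E e^{\gamma\|u(t)\|^2}\le e^{\gamma(e^{-at}\|v\|^2+K/a)},\qquad\E\exp\Big(\gamma\int_0^tD(u)\,\dd s\Big)\le e^{\gamma(\|v\|^2+Kt)}.
\]
To obtain (iii), it remains to check that $\|u\|_\infty^q\le C(1+D(u))$. For $q\le2$ this follows from $H^1\subset C_0$. For $\alpha_1>0$ and $q\le4$, we use $q\le2+q/2$ and
\[
\|u\|_\infty^{2+q/2}\le C\int|u|^{1+q/2}|\partial_xu|\,\dd x\le C\big(\|u\|_{L^{q+2}}^{q+2}+\|\partial_xu\|^2\big).
\]

\subsection{Proof of Lemma \ref{L:ac}}

We use a tail estimate of the kind introduced in \cite{W99}. Let $\|\bg-\bg^0\|\le1$ and $t_v=a^{-1}\log(1+\|v\|^2)$. By \eqref{lyap}, $\E\|u(t)\|^2\le1+K_0$ for $t\ge t_v$. By the energy identity, every interval $[t-1,t]\subset[t_v,\infty)$ contains a time $s$ with $\E\|u(s)\|_{H^1}^2\le C_*$.

Let $\chi_R=\chi(\cdot/R)$, where $0\le\chi\le1$ is smooth, vanishes on $[-1,1]$, and equals $1$ outside $[-2,2]$. It\^o's formula gives
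\[
\frac{\dd}{\dd t}\E\|\chi_Ru\|^2+a\E\|\chi_Ru\|^2\le CR^{-2}\E\|u\|^2+a^{-1}\|\chi_Rh\|^2+\sum_j\|\chi_Rg_j\|^2.
\]
Hence there is a function $\varpi$, with $\varpi(R)\to0$ as $R\to\infty$, such that
\[
\E\|\chi_Ru(t)\|^2\le\varpi(R)+C\big(e^{-a(t-t_v)}+\|\bg-\bg^0\|^2\big),\qquad t\ge t_v.
\]
Let $\mathcal M_0$ be the set of probability measures $\lambda$ on $H$ with $\int\|w\|_{H^1}^2\dd\lambda\le C_*$ and $\int\|\chi_Rw\|^2\dd\lambda\le\varpi(R)$ for all $R$. By Rellich's theorem, it is weakly compact. So is the set $\mathcal M$ of the measures $\int P_s^{\bg^0}(w,\cdot)\lambda(\dd w)$ with $\lambda\in\mathcal M_0$ and $s\in[0,1]$. Choose a compact set $\KK$ that has mass greater than $1-\e$ for every element of $\mathcal M$.

If the lemma fails for some $\OO\supset\KK$, there are $\bg^n\to\bg^0$, $v_n$, and $t_n$ with $t_n-t_{v_n}\to\infty$ and $P_{t_n}^{\bg^n}(v_n,\OO)<1-\e$. Choose $s_n\in[t_n-1,t_n]$ as above. The measures $P_{s_n}^{\bg^n}(v_n,\cdot)$ are tight, and their limit points lie in $\mathcal M_0$. By continuity of the transition function, a subsequence of $P_{t_n}^{\bg^n}(v_n,\cdot)$ converges to an element of $\mathcal M$. This contradicts the portmanteau theorem.

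\subsection{Covariation with a Brownian motion}

The next lemma concerns the regularized covariation of \cite{RV95}. Its exceptional set does not depend on $\Psi$, so $\Psi$ need not be adapted.

\begin{lemma}\label{L:cov}
Let $u$ be a solution of \eqref{cgl}, and let $g=\sum c_jg_j$ and $\beta=\sum c_j\beta_j$ with $c\in\ell^2$. There is a sequence $\e\to0$ along which the following holds almost surely. For every compact interval $I\subset(0,T)$ and every $\Psi\in C(I;H)$, the quantity $\e^{-1}\int_I(\|\Delta_\e u\|^2+|\Delta_\e\beta|^2)\,\dd t$ is bounded, and
\[
\frac1\e\int_I\langle\Psi,\Delta_\e u\rangle\,\Delta_\e\beta\,\dd t\to\int_I\langle\Psi,g\rangle\,\dd t.
\]
\end{lemma}

\begin{proof}
Let $\xi=\sum\beta_jg_j$. The processes $\e^{-1}\Delta_\e\xi\,\Delta_\e\beta$, $\e^{-1}\|\Delta_\e\xi\|^2$, and $\e^{-1}|\Delta_\e\beta|^2$ have means $g$, $\|\bg\|^2$, and $\|c\|_{\ell^2}^2$. Their variances are bounded, and their values at times more than $\e$ apart are independent. So their time integrals converge in mean square to the integrals of the means. Along a subsequence, the convergence holds almost surely on all intervals with rational endpoints. Approximating $\Psi$ by step functions, we get the lemma with $\xi$ in place of $u$.

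It remains to show that $\e^{-1}\int_I\|\Delta_\e(u-\xi)\|^2\dd t\to0$. The function $y=u-z$ solves $\partial_ty=Ly+h-F(u)$, and $F(u)$ is locally bounded in $H$ for $t>0$. Hence $\partial_ty\in L^2_{\rm loc}((0,T);H)$, and $y$ contributes $O(\e)$. Moreover,
\[
\E\|\Delta_\e(z-\xi)(t)\|^2=\E\|(e^{\e L}-1)z(t)\|^2+\sum_j\int_0^\e\|(e^{sL}-1)g_j\|^2\dd s.
\]
For $w\in H^1$, the quantity $\e^{-1}\|(e^{\e L}-1)w\|^2$ is at most $C\|w\|_{H^1}^2$ and tends to zero. By dominated convergence, the integral of the right-hand side over $[0,T]$ is $o(\e)$. Passing to a further subsequence completes the proof.
\end{proof}

\subsection{Unique continuation}

The following lemma is of a classical type, and we include the short Carleman argument.

\begin{lemma}\label{L:uc}
Let $p\in C([0,T];H)$ solve the equation in \eqref{adj}, with $u\in C((0,T];Y)$. If $p$ vanishes on a non-empty open rectangle $I\times J\subset(0,T)\times\R$, then $p(T)=0$.
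\end{lemma}

\begin{proof}
Away from $t=0$ we have $|\partial_tp+\bar\nu\partial_{xx}p|\le C|p|$, and $p$ has the regularity stated before \eqref{zeroqv}. Let $\varphi(s)=s^2/2$, $\tau>0$, and $\lambda\in\C$. For a compactly supported $f\in H^1(\R)$, substituting $w=e^{\tau\varphi}f$ and expanding the square gives
\begin{equation}\label{carl}
\|e^{\tau\varphi}(f'-\lambda f)\|^2\ge\tau\|e^{\tau\varphi}f\|^2+\|(\tau s+\re\lambda)e^{\tau\varphi}f\|^2.
\end{equation}

{\it Step 1.} Let $f\in H^2$ have compact support in $s\le-1$. Write $\partial_s^2-\lambda^2=(\partial_s+\lambda)(\partial_s-\lambda)$ with $\re\lambda\le0$. Applying \eqref{carl} twice gives $\tau^{3/2}\|e^{\tau\varphi}f\|\le\|e^{\tau\varphi}(f''-\lambda^2f)\|$. By the Fourier transform in $t$,
\begin{equation}\label{carl2}
\tau^{3/2}\|e^{\tau\varphi(x-b)}f\|_{L^2(\R^2)}\le\|e^{\tau\varphi(x-b)}(\partial_{xx}+\bar\nu^{-1}\partial_t)f\|_{L^2(\R^2)}
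\end{equation}
for functions $f(t,x)$ with compact support in $x\le b-1$.

Fix $(t_0,x_0)\in I\times J$ and $b>x_0+2$. Let $\chi=\chi_1(t)\chi_2(x)$, where $\chi_1\in C_c^\infty(I)$ equals $1$ near $t_0$, and the smooth function $\chi_2$ equals $1$ for $x\le b-2$ and $0$ for $x\ge b-1$. Put $\psi=\varphi(x-b)-K(t-t_0)^2$, with $K$ so large that $\psi\le2$ on the part of the support of $\nabla\chi$ where $x\ge x_0$. Apply \eqref{carl2} to $f=e^{-\tau K(t-t_0)^2}\chi p\,\I_{\{x>x_0\}}$. For $\tau\ge1$, we get
\[
(\tau^{3/2}-C\tau)\,\|e^{\tau\psi}\chi p\|_{L^2(x>x_0)}\le Ce^{2\tau}.
\]
Letting $\tau\to\infty$, we see that $\chi p=0$ where $x>x_0$ and $\psi>2$. So $p(t_0,x)=0$ for $x_0<x<b-2$. Since $b$ is arbitrary and the same argument applies to the left of $x_0$, we have $p(t_0)=0$.

{\it Step 2.} Let $f(s)=\chi(s)p(T-s)$ for $0\le s\le T-t_0$, and $f(s)=0$ otherwise. Here $\chi$ is smooth, vanishes near $0$, and equals $1$ for $s\ge\delta$. By \eqref{carl} and the Fourier transform in $x$, with norms in $L^2(\R^2)$,
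\[
\tau^{1/2}\|e^{\tau\varphi}f\|\le\|e^{\tau\varphi}(\partial_s-\bar\nu\partial_{xx})f\|\le C\|e^{\tau\varphi}f\|+C_\delta\,e^{\tau\delta^2/2}.
\]
Letting $\tau\to\infty$ shows that $f=0$ for $s>\delta$. Since $\delta$ is arbitrary, $p(T)=0$.
\end{proof}

\addcontentsline{toc}{section}{Bibliography}
\begin{thebibliography}{GHM18}

\bibitem[AS05]{AS05} A. Agrachev and A. Sarychev. Navier--Stokes equations: controllability by means of low modes forcing. \emph{J. Math. Fluid Mech.}, 7:108--152, 2005.

\bibitem[BKS20]{BKS20} O. Butkovsky, A. Kulik, and M. Scheutzow. Generalized couplings and ergodic rates for SPDEs and other Markov models. \emph{Ann. Appl. Probab.}, 30:1--39, 2020.

\bibitem[DZ14]{DZ14} G. Da Prato and J. Zabczyk. \emph{Stochastic Equations in Infinite Dimensions}. Second edition, Cambridge University Press, 2014.

\bibitem[GHM18]{GHM18} N. Glatt-Holtz, D. Herzog, and J. Mattingly. Scaling and saturation in infinite-dimensional control problems with applications to stochastic partial differential equations. \emph{Ann. PDE}, 4, 2018.

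\bibitem[HM06]{HM06} M. Hairer and J. Mattingly. Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.}, 164:993--1032, 2006.

\bibitem[HM11]{HM11} M. Hairer and J. Mattingly. A theory of hypoellipticity and unique ergodicity for semilinear stochastic PDEs. \emph{Electron. J. Probab.}, 16:658--738, 2011.

\bibitem[HMS11]{HMS11} M. Hairer, J. Mattingly, and M. Scheutzow. Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations. \emph{Probab. Theory Related Fields}, 149:223--259, 2011.

\bibitem[KNS20]{KNS20} S. Kuksin, V. Nersesyan, and A. Shirikyan. Exponential mixing for a class of dissipative PDEs with bounded degenerate noise. \emph{Geom. Funct. Anal.}, 30:126--187, 2020.

\bibitem[KS12]{KS12} S. Kuksin and A. Shirikyan. \emph{Mathematics of Two-Dimensional Turbulence}. Cambridge University Press, 2012.

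\bibitem[LL26]{LL26} R. Liu and K. Lu. Spectral gap for the three-dimensional damped cubic wave equation with degenerate noise. arXiv:2608.28459.

\bibitem[LXZ26a]{LXZ26a} Z. Liu, S. Xiang, and Z. Zhang. Exponential mixing for the stochastic Allen--Cahn equation with localized white noise. arXiv:2605.06009.

\bibitem[LXZ26b]{LXZ26b} Z. Liu, S. Xiang, and Z. Zhang. Exponential mixing for the stochastic Navier--Stokes equation with localized noise. arXiv:2608.28964.

\bibitem[MP06]{MP06} J. Mattingly and \'E. Pardoux. Malliavin calculus for the stochastic 2D Navier--Stokes equation. \emph{Comm. Pure Appl. Math.}, 59:1742--1790, 2006.

\bibitem[Ner21]{N21} V. Nersesyan. The complex Ginzburg--Landau equation perturbed by a force localised both in physical and Fourier spaces. arXiv:2103.06493.

\bibitem[Ner22]{N22} V. Nersesyan. Ergodicity for the randomly forced Navier--Stokes system in a two-dimensional unbounded domain. \emph{Ann. Henri Poincar\'e}, 23, 2022.

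\bibitem[NP26]{NP26} V. Nersesyan and T. Pan. Polynomial mixing for the weakly damped stochastic nonlinear Schr\"odinger equation on the whole space. arXiv:2609.08935.

\bibitem[NZ24a]{NZ24} V. Nersesyan and M. Zhao. Exponential mixing for the white-forced complex Ginzburg--Landau equation in the whole space. \emph{SIAM J. Math. Anal.}, 56, 2024. arXiv:2308.04918.

\bibitem[NZ24b]{NZ24b} V. Nersesyan and M. Zhao. Polynomial mixing for the white-forced Navier--Stokes system in the whole space. arXiv:2410.15727.

\bibitem[PHZ20]{PHZ20} X. Peng, J. Huang, and R. Zhang. Ergodicity and exponential mixing of the real Ginzburg--Landau equation with a degenerate noise. arXiv:2003.00250.

\bibitem[Rud87]{R87} W. Rudin. \emph{Real and Complex Analysis}. Third edition, McGraw-Hill, 1987.

\bibitem[RV95]{RV95} F. Russo and P. Vallois. The generalized covariation process and It\^o formula. \emph{Stochastic Process. Appl.}, 59:81--104, 1995.

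\bibitem[Vil09]{V09} C. Villani. \emph{Optimal Transport: Old and New}. Springer, 2009.

\bibitem[Wan99]{W99} B. Wang. Attractors for reaction-diffusion equations in unbounded domains. \emph{Phys. D}, 128:41--52, 1999.

\end{thebibliography}

\end{document}
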